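\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\LL}{\mathcal L(S)}
\newcommand{\QQ}{\mathcal Q(S)}
\newcommand{\Kapp}{K^{app}(S)}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Attainable fields of polycrystals]{The attainable fields of the polycrystal differential inclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine all the average fields of the differential inclusion $\nabla u\in K$, where $K$ consists of the multiples of the rotated copies of a positive definite $3\times3$ matrix. The inner bound of Albin, Nesi and Palombaro turns out to be exact. The matching outer bound comes from the Morse inequalities, and we prove it in a quantitative form. As a consequence we find exactly which part of the Avellaneda--Cherkaev--Lurie--Milton lower bound on the conductivity of a polycrystal is attained. When the crystal has three distinct conductivities, we improve that bound everywhere else, by a term of optimal order.
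\end{abstract}
\maketitle

\section{Introduction}

We determine the average fields of a differential inclusion that describes the least conducting polycrystals in three dimensions \cite{ACLM}, \cite{NM}. Fix $S=\diag(s_1,s_2,s_3)$ with
\begin{equation}\label{cS}
0<s_1\le s_2\le s_3,\qquad s_1+s_2+s_3=1 .
\end{equation}
Equal eigenvalues are allowed unless we say otherwise. Put
\[
K_+(S):=\{\la R^tSR:\ \la\ge0,\ R\in SO(3)\},\qquad K(S):=K_+(S)\cup(-K_+(S)).
\]
Let $C=[0,1]^3$, and let $W^{1,2}_{C,A}$ be the set of maps $u\in W^{1,2}_{\rm loc}(\R^3;\R^3)$ such that $u-Ax$ is $C$-periodic. The inclusion is
\begin{equation}\label{diffin}
\nabla u\in K(S)\ \text{ a.e.},\qquad u\in W^{1,2}_{C,A}.
\end{equation}
As in \cite{ANP}, a symmetric matrix $A$ belongs to $\Kapp$ if there is a sequence $u_j\in W^{1,2}_{C,A}$, bounded in $W^{1,2}_{\rm loc}$, such that $|\nabla u_j|^2$ is equi-integrable on $C$ and $\dist(\nabla u_j,K(S))\to0$ in measure on $C$. The set $K^*(S)$ consists of the diagonal elements of $\Kapp$ with unit trace and eigenvalues in $[s_1,s_3]$.

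Subsets of $K^*(S)$ were constructed by Avellaneda, Cherkaev, Lurie and Milton \cite{ACLM} and by Nesi and Milton \cite{NM}; see also \cite{Nesi}. For distinct $s_i$, Albin, Nesi and Palombaro found a larger set $\LL\subset K^*(S)$ \cite[Theorem 5.7]{ANP}, and later proved that it is stable under lamination \cite{ANP2}. Both papers leave the characterization of $K^*(S)$ open. The first also points out that outer bounds are lacking, even for uniaxial $S$ and even for exact solutions, and asks whether $\LL$ exhausts the rank-one convex hull.

In this paper we settle these questions. For a positive definite $X$ with eigenvalues $\la_1\le\la_2\le\la_3$, set
\begin{equation}\label{md}
\begin{gathered}
m(X):=\frac{\la_1+\la_3-2\la_2}{\la_2},\qquad
d(X):=\frac{(\la_2-\la_1)(\la_3-\la_2)}{\la_2^2},\\
q_p(X):=6+2p\,m(X)-p(p-1)\,d(X),\qquad J(X):=\{p\in\R:\ q_p(X)\ge0\}.
\end{gathered}
\end{equation}
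The set $J(X)$ is an interval. We prove that the nonzero elements of $\Kapp$ are definite, and that for positive definite $A$
\[
A\in\Kapp\quad\Longleftrightarrow\quad J(S)\subset J(A)
\]
(Theorem \ref{main}). For distinct $s_i$ this says that
\[
K^*(S)=\LL .
\]
In that case we also prove the estimate
\[
\dist(A,\Kapp)\le c\,\|\dist(\nabla u,K(S))\|_{L^2(C)}\qquad\text{for all }u\in W^{1,2}_{C,A}
\]
(Theorem \ref{stable}), and we show that \eqref{diffin} has exact solutions at every interior point (Theorem \ref{exact}). The rank-one convex and quasiconvex hulls defined by functions of quadratic growth both equal $\Kapp$ (Corollary \ref{hulls}). The consequences for conductivity are in Theorem \ref{Gclosure}.

The first step towards the outer bound is to find quasiconvex functions that detect the boundary of $\LL$. We start from the determinant, restricted to the symmetric matrices with negative middle eigenvalue. This is the difference of two of the functions introduced by \v Sver\'ak \cite{Sv}, and his count of critical points, combined with the strong Morse inequalities, shows that it is quasiconvex on Hessians. Alternating sums of this kind also appear in the work of Chen, Trudinger and Wang \cite{CTW} on maximum estimates. We integrate the translates of this function by $tI$ against the weight $t^{p-4}$. A similar integration produces the Burkholder function in the plane \cite{BM}, whose quasiconvexity on Hessians was proved through Morse theory by Guerra \cite{Gu}. What is specific to our problem is that the integral is a multiple of $q_p$, and that the two roots of $q_p(S)=0$ give precisely the two boundary curves found in \cite{ANP}.

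The second step overcomes two obstacles: these functions have cubic growth, while approximate solutions are controlled only in $L^2$, and $K(S)$ contains matrices of both signs. We show that an approximate solution can be replaced by the gradient of a convex function, with a controlled error.

Two problems remain open. We do not describe the whole set of effective conductivities, only its contact with the lower bound and the order at which it leaves that bound. For distinct $s_i$, we also do not know whether \eqref{diffin} has exact solutions when $A\notin K(S)$ lies on the boundary of $\LL$.

Throughout, $|X|$ is the Euclidean norm, $\la_1(X)\le\la_2(X)\le\la_3(X)$ are the eigenvalues of a symmetric matrix, and $\e_1,\e_2,\e_3$ is the canonical basis. We set $i_2(X):=\frac12\big((\Tr X)^2-\Tr X^2\big)$ and recall that $\Tr$, $i_2$ and $\det$ are null Lagrangians. We write $a\lesssim b$ if $a\le cb$, where $c>0$ depends only on $S$, and on the exponent $p$ when there is one.

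\section{Physical motivation: the lower bound for polycrystals}\label{physics}

Consider a crystal with conductivity $\Sigma=\diag(\sigma_1,\sigma_2,\sigma_3)$, where $\sigma_1\ge\sigma_2\ge\sigma_3>0$. A polycrystal is a field $\sigma(x)=R(x)^t\Sigma R(x)$ with $R$ measurable, $C$-periodic and valued in $SO(3)$. Its effective conductivity is the symmetric matrix $\sigma^*$ such that
\begin{equation}\label{eff}
\Tr(A\sigma^*A^t)=\min_{u\in W^{1,2}_{C,A}}\int_C\Tr(\nabla u\,\sigma\,\nabla u^t)\,dx\qquad\text{for all }A .
\end{equation}
The closure $G(\Sigma)$ of the set of all such $\sigma^*$ is called the $G$-closure. It is invariant under rotations and stable under layering; see \cite{Milton}.

Let $\theta>0$ be defined by $\sum_i\theta/(\theta+\sigma_i)=1$, and set
\begin{equation}\label{defS}
S:=\theta(\theta I+\Sigma)^{-1},\qquad S^*:=\theta(\theta I+\sigma^*)^{-1}.
\end{equation}
Then $S$ satisfies \eqref{cS}. The lower bound of \cite{ACLM} states that every $\sigma^*\in G(\Sigma)$ satisfies
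\begin{equation}\label{ACLM}
\det\sigma^*-\theta^2\Tr\sigma^*-2\theta^3\ge0,\qquad\text{or equivalently}\qquad \Tr S^*\le1 .
\end{equation}
Schulgasser's sphere assemblage \cite{Sch} attains it when the crystal is uniaxial. Nesi and Milton \cite{NM} observed that every $S^*\in K^*(S)$ gives a point of $G(\Sigma)$ at which \eqref{ACLM} is an equality; see \cite[Lemma 2.2]{ANP}. The next theorem identifies all such points. In its statement, $\QQ$ is the set of positive definite $X$ with $J(S)\subset J(X)$.

\begin{theorem}\label{Gclosure}
Let $S$ and $S^*$ be given by \eqref{defS}.
\begin{itemize}
\item[(i)] A positive definite $\sigma^*$ with $\Tr S^*=1$ belongs to $G(\Sigma)$ if and only if $S^*\in\QQ$.
\item[(ii)] If the $\sigma_i$ are distinct, there is $c=c(S)>0$ such that
\begin{equation}\label{newbound}
\Tr S^*\le 1-c\,\dist(S^*,\QQ)^2\qquad\text{for all }\sigma^*\in G(\Sigma).
\end{equation}
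\item[(iii)] The exponent $2$ in \eqref{newbound} cannot be replaced by a smaller one.
\end{itemize}
\end{theorem}

The proof is postponed to Section \ref{proofG}.

\section{Critical exponents: the set $\QQ$}\label{secQ}

For positive definite $X$ put $\xi:=1-\la_1/\la_2\in[0,1)$ and $\zeta:=\la_3/\la_2-1\ge0$. Then $m=\zeta-\xi$ and $d=\xi\zeta$, so $-\xi$ and $\zeta$ are the roots of $z^2-mz-d$. Hence $(m,d)$ is a homeomorphism from the ordered positive triples of unit sum onto the region $\{d\ge0,\ 1+m-d>0\}$.

The function $p\mapsto q_p(X)$ is concave, with $q_0=6$ and $q_3=6(1-\xi)(1+\zeta)>0$. Thus $J(X)$ is a closed interval with endpoints
\[
-\infty\le p_-(X)<0,\qquad 3<p_+(X)\le+\infty .
\]
Both are finite exactly when $X$ has distinct eigenvalues.

\begin{definition}
The cone $\QQ$ consists of the positive definite symmetric matrices $X$ with $p_-(X)\le p_-(S)$ and $p_+(X)\ge p_+(S)$.
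\end{definition}

\begin{lemma}\label{ecc}
Let $X$ be positive definite and $p\in J(X)$. If $p>3$, then $p\xi\le3$. If $p<0$, then $|p|\zeta\le3$. These inequalities are strict when $d(X)>0$.
\end{lemma}

\begin{proof}
With $r=-p$ we have
\[
q_p=2(3-p\xi)-p\zeta\,(p\xi-\xi-2)=2(3-r\zeta)-r\xi\,(r\zeta+\zeta-2).
\]
If $p>3$ and $p\xi\ge3$, then $p\xi-\xi-2>0$. So $q_p\le0$, with equality only if $p\xi=3$ and $\zeta=0$. The second expression deals with $p<0$ in the same way.
\end{proof}

It follows that $\la_3/\la_1$ is bounded on $\QQ$, and that $\QQ\cup\{0\}$ is closed.

If $d(S)=0$, then $J(S)=\{p:3+p\,m(S)\ge0\}$ is unbounded. In this case $X\in\QQ$ if and only if $d(X)=0$ and $m(X)$ lies between $0$ and $m(S)$.

If $d(S)>0$, write $p_\pm:=p_\pm(S)$. Then $\QQ$ is defined by the two inequalities $q_{p_\pm}(X)\ge0$, which are affine in $(m,d)$. So in these coordinates $\QQ$ is the \emph{triangle} with vertices
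\begin{equation}\label{triangle}
(m(S),d(S)),\qquad(-3/p_+,0),\qquad(-3/p_-,0).
\end{equation}
Its two sides through $S$ are the rank-one segments of \cite{ANP}, which we now describe in our notation.

\begin{lemma}\label{sides}
Let $S$ have distinct eigenvalues, let $\xi,\zeta,m,d$ refer to $S$, and let $p\in\{p_-,p_+\}$. Set
\[
\gamma:=-\frac3p-m=\frac{(1-p)\,d}{2}.
\]
There is a unit vector $n=(n_1,0,n_3)$ with $n_1n_3\ne0$ such that the matrix
\begin{equation}\label{Xtau}
X_\tau:=S/s_2+\tau\gamma\,n\otimes n,\qquad\tau\in\R,
\end{equation}
has eigenvalues $1$, $1+z_1$, $1+z_2$, where $z_1,z_2$ are the roots of
\begin{equation}\label{roots}
z^2-(m+\tau\gamma)z-(1-\tau)d=0 .
\end{equation}
As $\tau$ runs over $[0,1]$, the matrix $X_\tau$ traces the side $\{q_p=0\}$ of the triangle.
\end{lemma}

\begin{proof}
The two expressions for $\gamma$ agree because $q_p(S)=0$. On $\e_2^\perp$ the matrix $X_\tau-I$ has trace $m+\tau\gamma$ and determinant $-d+\tau\gamma(\zeta n_1^2-\xi n_3^2)$. By Lemma \ref{ecc}, $\gamma<-\zeta$ if $p=p_+$, and $\gamma>\xi$ if $p=p_-$. In both cases $d/\gamma\in(-\xi,\zeta)$, so we can choose $n$ with $\zeta n_1^2-\xi n_3^2=d/\gamma$ and $n_1n_3\neq0$. This gives \eqref{roots}.

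For $\tau\in[0,1]$ we have $z_1z_2\le0$, so $1$ is the middle eigenvalue. The matrix $X_\tau$ is positive definite because $X_0$ and $X_1$ are, and its coordinates are $(m+\tau\gamma,(1-\tau)d)$.
\end{proof}

\subsection{Comparison with the known inner bound}

We recall the definition of $\LL$ from \cite[Section 5]{ANP}, where the $s_i$ are distinct. Let $u_\alpha<u_\beta$ be the roots of
\[
H(u):=6s_2u^2+(s_1s_3-3s_2-4s_2^2)\,u+2s_2^2 .
\]
For each root $u$, take a rank-one segment in a direction $n\otimes n$, with $n\perp\e_2$, from $(u/s_2)S$ to a matrix with eigenvalues $u,u,1-2u$. Along these two segments the ordered eigenvalues, normalized to unit sum, trace curves $\Gamma_\alpha$ and $\Gamma_\beta$. The set $\LL$ is the closed region of the unit-trace plane bounded by these curves and their images under permutations.

\begin{proposition}\label{compare}
If the $s_i$ are distinct, then $\LL$ is the set of diagonal matrices of unit trace in $\QQ$.
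\end{proposition}

\begin{proof}
Using $s_2=s_2(s_1+s_3)+s_2^2$, we find
\begin{align*}
3(p-1)^2H\Big(\frac p{3(p-1)}\Big)
&=p(p-1)s_1s_3-p(p-3)s_2(s_1+s_3)+(p-2)(p-3)s_2^2\\
&=s_2^2\,q_p(S).
\end{align*}
So $u_\alpha$ and $u_\beta$ are the values of $u=p/(3(p-1))$ at $p_-$ and $p_+$, and $(1-2u)/u=1-3/p$. After division by $u$, the segment above joins $S/s_2$ to a matrix with eigenvalues $1,1,1-3/p$, and it keeps the eigenvalue $1$ on $\e_2$. The trace and determinant of $X-I$ on $\e_2^\perp$ are affine along it. Hence $\Gamma_\alpha$ and $\Gamma_\beta$ are the two sides of the triangle \eqref{triangle} through $S$. The third side lies in $\{d=0\}$, which corresponds to the walls of the sextant of ordered triples.
\end{proof}

\section{Solutions to the differential inclusion}\label{secinner}

For distinct $s_i$, the attainability of $\LL$ is the theorem of \cite{ANP}. We give a short proof, because we need to control the supports of the laminates. The mechanism is the one discovered there: the line \eqref{Xtau} crosses the uniaxial matrices and then meets, to first order, a rescaled copy of itself. Laminates are recalled in Appendix \ref{CT}.

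\begin{proposition}\label{lam}
Let $S$ have distinct eigenvalues. Let $\mathcal O\supset\QQ$ be an open cone of symmetric matrices, invariant under conjugation by rotations. For $A\in\mathcal O$ set
\[
h(A):=\inf_\nu\int\dist(X,K_+(S))\,d\nu(X),
\]
where $\nu$ ranges over the laminates of finite order with barycenter $A$ and support in $\mathcal O$. Then $h=0$ on $\QQ$.
\end{proposition}

\begin{proof}
The function $h$ is nonnegative and positively $1$-homogeneous, and it depends only on the eigenvalues. It is convex on every rank-one segment contained in $\mathcal O$. Since the symmetric matrices have a basis of rank-one matrices, $h$ is separately convex in suitable coordinates, and therefore locally Lipschitz.

Fix $p\in\{p_-,p_+\}$ and use the notation of Lemma \ref{sides}. The function $\varphi(\tau):=h(X_\tau)$ is convex on a neighbourhood of $[0,1]$, and $\varphi(0)=0$. Put $\omega:=-pd/3$. Then $\omega<1$ by Lemma \ref{ecc}, and $2(\gamma-\omega)=(1-3/p)\,\omega$. So by \eqref{roots}, for small $\ep$ of either sign, the eigenvalues of $X_{1+\ep}$ are
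\[
1,\qquad 1+\ep\omega+O(\ep^2),\qquad (1-3/p)(1+\ep\omega/2)+O(\ep^2).
\]
Thus $X_{1+\ep}$ and $(1+\ep\omega)X_{1-\ep}$ have the same eigenvalues up to $O(\ep^2)$. For small $\ep>0$, this and the convexity of $\varphi$ give
\[
(1+2\ep)\,\varphi(1-\ep)\le\varphi(1+\ep)=(1+\ep\omega)\,\varphi(1-\ep)+O(\ep^2).
\]
Hence $(2-\omega)\varphi(1)\le0$, and so $\varphi=0$ on $[0,1]$. We have shown that $h$ vanishes at every point of $\QQ$ where $q_{p_+}q_{p_-}=0$.

Now let $A\in\QQ$ be arbitrary. The set of $\tau$ with $A+\tau\,\e_1\otimes\e_1\in\QQ$ is compact. At the endpoints of its component containing $0$ we have $q_{p_+}q_{p_-}=0$. By convexity, $h(A)=0$.
\end{proof}

If $S'$ is another matrix satisfying \eqref{cS}, then
\begin{equation}\label{perturb}
\dist(X,K_+(S))\le\dist(X,K_+(S'))+\sqrt3\,|S-S'|\,|X| .
\end{equation}
Moreover $\int|X|\,d\nu\le\Tr A$ whenever $\nu$ has barycenter $A$ and is supported in positive definite matrices. So a small change of $S$ has a small effect on the integral defining $h$.

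\begin{corollary}\label{inner}
Let $S$ satisfy \eqref{cS} and let $A\in\QQ$. There are laminates of finite order $\nu_k$, with barycenter $A$, such that
\begin{equation}\label{nuk}
\int\dist(X,K_+(S))\,d\nu_k\to0,\qquad\sup_k\int|X|^3\,d\nu_k<\infty .
\end{equation}
Moreover $A\in\Kapp$, and the eigenvalues of $A/\Tr A$ lie in $[s_1,s_3]$.
\end{corollary}

\begin{proof}
Let $\mathcal O:=\{X:0<\la_3(X)<M\la_1(X)\}$ with $M$ large. If $d(S)>0$, Proposition \ref{lam} gives laminates supported in $\mathcal O$ with the first property. If $d(S)=0$, let $S_k$ have coordinates $(m(S),1/k)$, for large $k$. The cones $\mathcal Q(S_k)$ decrease with $k$ and contain $\QQ$, so one $M$ serves for all of them. We apply Proposition \ref{lam} to $S_k$ and use \eqref{perturb}.

On $\mathcal O$ we have $|X|^3\lesssim\det X$, and $\int\det X\,d\nu_k=\det A$. This proves \eqref{nuk}. Proposition \ref{maps} turns the $\nu_k$ into maps $u_k\in W^{1,2}_{C,A}$, bounded in $W^{1,3}(C)$, with $\dist(\nabla u_k,K_+(S))\to0$ in $L^1(C)$. Hence $A\in\Kapp$. Finally, the closed convex cone $\{X: s_1(\Tr X)I\le X\le s_3(\Tr X)I\}$ contains $K_+(S)$, so it contains $A$ by Jensen's inequality.
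\end{proof}

\subsection{Exact solutions}

\begin{theorem}\label{exact}
Let $S$ have distinct eigenvalues, and let $A$ belong to the interior
\[
\mathcal U:=\{X>0:\ q_{p_+}(X)>0,\ q_{p_-}(X)>0\}
\]
of $\QQ$. Then \eqref{diffin} has a solution $u\in W^{1,3}_{\rm loc}$ with $u=Ax$ on $\partial C$.
\end{theorem}

\begin{proof}
Let $B\in\mathcal U$, and let $S'$ have coordinates $(m(S),d(S)-\delta)$ with $\delta>0$ small. Then $J(S)$ lies in the interior of $J(S')$, and $p_\pm(S')\to p_\pm$ as $\delta\to0$. So $B\in\mathcal Q(S')\subset\mathcal U$. Apply Proposition \ref{lam} to $S'$ with $\mathcal O=\mathcal U$, and then use \eqref{perturb} and Proposition \ref{maps}. For any bounded open $\Omega$ and any $\ep>0$, we obtain a piecewise affine Lipschitz map $v$ with $v=Bx$ on $\partial\Omega$ and
\[
|v-Bx|<\ep,\qquad\nabla v\in\mathcal U\ \text{ a.e.},\qquad\int_\Omega\dist(\nabla v,K_+(S))\,dx<\ep|\Omega| .
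\]

We iterate as in \cite{MS}, starting from $u_0=Ax$ and extending each $u_k-Ax$ periodically. Given $u_k$, choose $\rho_k\le\rho_{k-1}/2$ so that mollification at scale $\rho_k$ changes $\nabla u_k$ by at most $2^{-k}$ in $L^1(C)$. Apply the construction above on a large finite number of the affine pieces of $u_k$. This gives a piecewise affine Lipschitz map $u_{k+1}$ with the same boundary values, with $\nabla u_{k+1}\in\mathcal U$ a.e., and with
\[
\|u_{k+1}-u_k\|_\infty\le2^{-k}\rho_k,\qquad\int_C\dist(\nabla u_{k+1},K_+(S))\,dx\le2^{-k}.
\]
As before, $\int_C|\nabla u_k|^3\lesssim\det A$. So $u_k$ converges uniformly to some $u\in W^{1,3}_{\rm loc}$, and $\|u-u_k\|_\infty\le2^{1-k}\rho_k$. The mollifications of $\nabla u$ and $\nabla u_k$ at scale $\rho_k$ therefore differ by $O(2^{-k})$. It follows that $\nabla u_k\to\nabla u$ in $L^1(C)$, and $\nabla u\in K_+(S)$ a.e.
\end{proof}

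\section{Morse inequalities: the functions $\Psi_p$}\label{secMorse}

For symmetric $X$ define
\[
F(X):=\begin{cases}\det X&\text{if }\la_2(X)<0,\\ 0&\text{if }\la_2(X)\ge0.\end{cases}
\]
This function is continuous, because the determinant vanishes where $\la_2=0$. Let $F_k(X)$ equal $|\det X|$ if $X$ has exactly $k$ negative eigenvalues, and $0$ otherwise. These are \v Sver\'ak's functions \cite{Sv}, and $F=F_2-F_3$. The next proof follows his method.

\begin{proposition}\label{morse}
For every symmetric $B$ and every $C$-periodic $\phi\in W^{2,\infty}(\R^3)$,
\[
\int_CF(B+D^2\phi)\,dx\ge F(B).
\]
The same inequality holds for $F-\det$.
\end{proposition}

\begin{proof}
By approximation we may assume that $\phi$ is smooth and that $B$ is invertible, with $\ell$ negative eigenvalues. Put $Q(x):=\frac12Bx\cdot x$ and $g:=Q+\phi$. Almost every $y$ is a regular value of $\nabla g$. For such $y$, the function $g-y\cdot x$ has finitely many critical points, all nondegenerate. Let $M_k(y)$ be the number of those with index $k$.

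Take a smooth compactly supported $\chi$ equal to $1$ near $0$, and set
\[
\tilde g(x):=Q(x)+\chi(x/R)\,(\phi(x)-y\cdot x).
\]
The gradient of the second term is bounded independently of $R\ge1$. So for large $R$, the functions $\tilde g$ and $g-y\cdot x$ have the same critical points and agree near them. Since $\tilde g=Q$ outside a compact set, $\tilde g$ satisfies the Palais--Smale condition. For large $L$, its critical values lie in $(-L,L)$ and $\{\tilde g\le\pm L\}=\{Q\le\pm L\}$. The rational homology of the pair $(\{Q\le L\},\{Q\le-L\})$ has dimension one in degree $\ell$ and vanishes in all other degrees. The Morse inequalities \cite[Chapter I, \S4]{Chang} therefore state that
\[
\sum_{k=0}^3M_k(y)z^k=z^\ell+(1+z)(r_0+r_1z+r_2z^2),\qquad r_0,r_1,r_2\ge0 .
\]
Comparing coefficients,
\begin{equation}\label{count}
M_2(y)-M_3(y)=\delta_{\ell2}-\delta_{\ell3}+r_1\ge\delta_{\ell2}-\delta_{\ell3}.
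\end{equation}

For $j\in\mathbb Z^3$ we have $\nabla g(x+j)=\nabla g(x)+Bj$. Hence the area formula gives
\[
\int_CF_k(D^2g)\,dx=\int_{B(C)}M_k(y)\,dy .
\]
Integrating \eqref{count} over $B(C)$, which has volume $|\det B|$, proves the first assertion. The second follows because $\det$ is a null Lagrangian.
\end{proof}

For $p\notin[0,3]$ and symmetric $X$, define
\begin{equation}\label{Psi}
\Psi_p(X):=\begin{cases}
\displaystyle\int_0^1(F-\det)(X-tI)\,t^{p-4}\,dt&\text{if }p>3,\\[3mm]
\displaystyle\int_1^\infty F(X-tI)\,t^{p-4}\,dt&\text{if }p<0.
\end{cases}
\end{equation}
Note that $(F-\det)(X-tI)$ equals $-\det(X-tI)$ for $t<\la_2(X)$, and vanishes otherwise. The integrals converge absolutely and define locally Lipschitz functions. By Fubini's theorem, $\Psi_p$ satisfies the inequality of Proposition \ref{morse}.

Put $\pi_p:=p(p-1)(p-2)(p-3)>0$ and $\kappa:=s_1/|S|$. Since $\la_1(Y)=\kappa|Y|$ on $K_+(S)$, every symmetric $X$ satisfies
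\begin{equation}\label{kappa}
\la_1(X)\ge\kappa|X|-2\dist(X,K_+(S)).
\end{equation}

\begin{lemma}\label{Psilemma}
Let $p\in J(S)\setminus[0,3]$.
\begin{itemize}
\item[(i)] If $X>0$ and $\la_2(X)=1$, then $\Psi_p(X)=-q_p(X)/\pi_p$.
\item[(ii)] $\Psi_p\le0$ on $K_+(S)$.
\item[(iii)] If $X\ge0$, then $\Psi_p(X)\lesssim\Tr X+i_2(X)$.
\item[(iv)] If $X\ge0$ and $\delta=\dist(X,K_+(S))$, then $\Psi_p(X)\lesssim\delta+\delta^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\det(X-tI)=(1-t)^3+m(1-t)^2-d(1-t)$. For $k=1,2,3$, the number
\[
\frac{k!}{(p-3)(p-2)\cdots(p-3+k)}
\]
equals $\int_0^1(1-t)^kt^{p-4}dt$ if $p>3$, and $-\int_1^\infty(1-t)^kt^{p-4}dt$ if $p<0$. Summing the three terms gives (i).

(ii) By continuity it suffices to consider $X\in K_+(S)$ with $\mu:=\la_2(X)>0$. Let $P(t):=\det(S/s_2-tI)$. If $p>3$, then
\[
\Psi_p(X)=-\mu^p\int_0^{\min(1,1/\mu)}P(t)\,t^{p-4}\,dt .
\]
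Now $P\ge0$ on $(0,s_1/s_2)$ and $P\le0$ on $(s_1/s_2,1)$. So as $T$ goes from $0$ to $1$, the integral $\int_0^TP\,t^{p-4}dt$ first increases from $0$ and then decreases to $q_p(S)/\pi_p\ge0$. It is therefore never negative. If $p<0$, then
\[
\Psi_p(X)=\mu^p\int_{\max(1,1/\mu)}^\infty P(t)\,t^{p-4}\,dt .
\]
Here $P\ge0$ on $(1,s_3/s_2)$ and $P\le0$ beyond. So as $T$ goes from $1$ to $\infty$, the integral $\int_T^\infty P\,t^{p-4}dt$ first decreases from $-q_p(S)/\pi_p\le0$ and then increases to $0$. It is never positive.

(iii) The function $(F-\det)(X-tI)$ is positive only if $\la_1<t<\la_2$, and then it is at most $t\la_2\la_3\le t\,i_2(X)$. The function $F(X-tI)$ is positive only if $\la_2<t<\la_3$, and then it is at most $t^2\la_3\le t^2\Tr X$. It remains to integrate in $t$.

(iv) Let $Y\in K_+(S)$ be nearest to $X$, so that $|Y|\le|X|$. If $\delta\ge\kappa|X|/4$, we use (iii). If $|X|\le2/\kappa$, we use (ii) and the local Lipschitz continuity of $\Psi_p$. In the remaining case, \eqref{kappa} gives $\la_1(X)\ge\kappa|X|/2\ge1$. For $p>3$ the integrand in \eqref{Psi} is then nonpositive. For $p<0$, scaling (i) and using $q_p(Y)\ge0$ gives
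\[
\Psi_p(X)=-\la_2(X)^p\,q_p(X)/\pi_p\le|q_p(X)-q_p(Y)|/\pi_p\lesssim\delta ,
\]
because all the eigenvalues of $X$ and $Y$ are comparable to $|X|$.
\end{proof}

\section{Characterization of the set $\Kapp$}\label{secouter}

The next two results concern functions of the form
\begin{equation}\label{f}
f(x)=\tfrac12Ax\cdot x+\phi(x),\qquad A\text{ symmetric},\quad\phi\text{ smooth and $C$-periodic}.
\end{equation}
Their proofs are postponed to Sections \ref{proofsign} and \ref{proofconvex}. The first shows that the negative half of $K(S)$ plays no role.

\begin{lemma}\label{sign}
If $\Tr A\ge0$, then
\[
\|\dist(D^2f,K_+(S))\|_{L^2(C)}\lesssim\|\dist(D^2f,K(S))\|_{L^2(C)} .
\]
\end{lemma}

The second shows that $f$ agrees with its convex envelope outside a set of small energy. Put
\[
w:=|D^2f|,\qquad e:=2\dist(D^2f,K_+(S)),
\]
so that, by \eqref{kappa},
\begin{equation}\label{cone}
D^2f\ge(\kappa w-e)I .
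\end{equation}
Let $N$ be the set of points $x$ such that $f(y)<f(x)+\nabla f(x)\cdot(y-x)$ for some $y\in\R^3$. It is open and periodic.

\begin{proposition}\label{convex}
There is $\eta\in(0,\kappa/2)$, depending only on $S$, such that if $\|e\|_{L^2(C)}<\eta\|w\|_{L^1(C)}$, then
\[
\int_{N\cap C}w^2\,dx\lesssim\int_Ce^2\,dx .
\]
\end{proposition}

We can now prove the outer bound.

\begin{proposition}\label{outer}
There is $\eta_0\in(0,1)$, depending only on $S$, with the following property. Let $A$ be symmetric with $\Tr A\ge0$, let $u\in W^{1,2}_{C,A}$, and suppose that
\[
\|\dist(\nabla u,K(S))\|_{L^2(C)}<\ep\le\eta_0|A| .
\]
Then $A\ge\frac\kappa2|A|\,I$, and $-q_p(A)\lesssim\ep/|A|$ for every $p\in J(S)\setminus[0,3]$.
\end{proposition}

\begin{proof}
Let $v:=u-Ax$, and let $\phi$ be a periodic solution of $\Delta\phi=\operatorname{div}v$. Since $K(S)$ consists of symmetric matrices,
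\[
\|\nabla v-D^2\phi\|_{L^2(C)}=\|\operatorname{curl}u\|_{L^2(C)}\le\sqrt2\,\ep .
\]
After mollifying $\phi$ we obtain $f$ as in \eqref{f} with $\|\dist(D^2f,K(S))\|_{L^2(C)}\le3\ep$. By Lemma \ref{sign}, $\|e\|_{L^2(C)}\lesssim\ep$. As $|A|\le\|w\|_{L^1(C)}$, Proposition \ref{convex} applies when $\eta_0$ is small. Averaging \eqref{cone} then gives $A\ge\frac\kappa2|A|I$. We rescale so that $\la_2(A)=1$. Then $|A|$ is comparable to $1$ and $\ep\lesssim1$.

Let $g$ be the convex envelope of $f$. It is finite because $f$ is bounded below. For $j\in\mathbb Z^3$ the difference $f(x+j)-f(x)$ is affine in $x$, so $g-\frac12Ax\cdot x$ is periodic. With $M=\max w$ and $y\in\R^3$, the convex function $\frac12\big(g(\cdot+y)+g(\cdot-y)\big)-\frac M2|y|^2$ lies below $f$, hence below $g$. Thus $0\le D^2g\le MI$.

Outside $N$ we have $g=f$, and so $D^2g=D^2f$ a.e.\ there. Since $\Tr$ and $i_2$ are null Lagrangians, it follows from Proposition \ref{convex} that
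\[
\int_{N\cap C}(\Tr+i_2)(D^2g)=\int_{N\cap C}(\Tr+i_2)(D^2f)\lesssim\int_{N\cap C}(w+w^2)\lesssim\ep .
\]
We apply Proposition \ref{morse} to $g$, and use Lemma \ref{Psilemma}(iv) outside $N$ and Lemma \ref{Psilemma}(iii) on $N$. By Lemma \ref{Psilemma}(i) we obtain
\[
-\frac{q_p(A)}{\pi_p}=\Psi_p(A)\le\int_C\Psi_p(D^2g)
\lesssim\int_{C\setminus N}(e+e^2)+\int_{N\cap C}(\Tr+i_2)(D^2g)\lesssim\ep .\qedhere
\]
\end{proof}

\begin{theorem}\label{main}
For every $S$ satisfying \eqref{cS},
\[
\Kapp=\QQ\cup\{0\}\cup(-\QQ).
\]
If the $s_i$ are distinct, then $K^*(S)=\LL$. Otherwise $K^*(S)$ is the union of the segments joining $I/3$ to $S$ and to its permutations.
\end{theorem}

\begin{proof}
Corollary \ref{inner} and the symmetry $u\mapsto-u$ give the inclusion $\supset$. Conversely, let $A\in\Kapp$ be nonzero; we may assume $\Tr A\ge0$. For the sequence $u_j$ in the definition, equi-integrability implies $\dist(\nabla u_j,K(S))\to0$ in $L^2(C)$. By Proposition \ref{outer}, $A$ is positive definite and $q_p(A)\ge0$ for all $p\in J(S)\setminus[0,3]$. Since $[0,3]\subset J(A)$, we have $A\in\QQ$.

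By the last assertion of Corollary \ref{inner}, $K^*(S)$ is the set of all diagonal matrices of unit trace in $\QQ$. Proposition \ref{compare} identifies this set when $d(S)>0$, and the description following Lemma \ref{ecc} identifies it when $d(S)=0$.
\end{proof}

\begin{theorem}\label{stable}
Let $S$ have distinct eigenvalues. For every $3\times3$ matrix $A$ and every $u\in W^{1,2}_{C,A}$,
\[
\dist(A,\Kapp)\lesssim\|\dist(\nabla u,K(S))\|_{L^2(C)} .
\]
\end{theorem}

\begin{proof}
The skew part of $A$ is bounded by the right-hand side. So we may assume that $A$ is symmetric and $\Tr A\ge0$. Let $\ep$ be any number larger than the right-hand side. If $\ep>\eta_0|A|$, we use $0\in\Kapp$.

Otherwise Proposition \ref{outer} applies. Normalize $\la_2(A)=1$. Then $|A|$ and $\ep$ are bounded, and $q_{p_\pm}(A)\ge-c\ep$. Let $(m,d)$ be the coordinates of $A$, and put $t:=6/(6+c\ep)$. The point $(tm,td)$ lies in the triangle \eqref{triangle}.

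We may assume $A\notin\QQ$. The triangle contains a neighbourhood of the origin in $\{d\ge0\}$, so $m^2+4d$ is bounded away from zero. Hence the roots of $z^2-tmz-td$ differ from those of $z^2-mz-d$ by $O(\ep)$. Moving the extreme eigenvalues of $A$ by these amounts produces a matrix in $\QQ$.
\end{proof}

\begin{corollary}\label{hulls}
Let $S$ satisfy \eqref{cS}. Consider the functions $\Phi$ on $3\times3$ matrices that vanish on $K(S)$ and satisfy $0\le\Phi(X)\le c_\Phi(1+|X|^2)$. The common zero set of the rank-one convex ones is $\Kapp$, and so is the common zero set of the quasiconvex ones.
\end{corollary}

\begin{proof}
A rank-one convex $\Phi$ is continuous and satisfies Jensen's inequality for laminates. By \eqref{nuk} it vanishes on $\QQ$, and likewise on $-\QQ$. Conversely, the quasiconvex envelope of $\dist(\cdot,K(S))^2$ belongs to both classes. Its value at $A$ is the infimum of $\int_C\dist(\nabla u,K(S))^2dx$ over $W^{1,2}_{C,A}$; see \cite{Dac}. If this vanishes, then $A$ is symmetric, and Proposition \ref{outer} gives $A\in\Kapp$ as in the proof of Theorem \ref{main}.
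\end{proof}

In particular $\Kapp$ contains every rank-one segment whose endpoints it contains. This recovers the stability under lamination proved in \cite{ANP2}.

\section{Proofs of Lemma \ref{sign}, Proposition \ref{convex} and Theorem \ref{Gclosure}}

On $K(S)$ the quadratic form $i_2(Y)$ is a fixed positive multiple of $|Y|^2$. By Young's inequality there are $c_1,c_2>0$, depending only on $S$, such that
\begin{equation}\label{garding}
|X|^2\le c_1\,i_2(X)+c_2\dist(X,K(S))^2\qquad\text{for all }X .
\end{equation}

\subsection{Proof of Lemma \ref{sign}}\label{proofsign}

The lemma is close to the work of Faraco and Zhong \cite{FZ} on quasiconvex truncations of $i_2$. We give a direct argument.

If $\Tr A=0$, then $\int_Ci_2(D^2f)=i_2(A)\le0$. So \eqref{garding} bounds $\|D^2f\|_{L^2(C)}$, which is enough since $0\in K_+(S)$.

If $\Tr A>0$, let $v$ minimize $\int_C\big(\frac12|\nabla v|^2+v\Delta f\big)$ among nonnegative periodic functions. The functional is coercive on this set because $\int_C\Delta f>0$. By the regularity theory for the obstacle problem \cite[Chapter IV]{KS}, $v\in W^{2,2}_{\rm loc}$ and $\Delta(f-v)\ge0$, with equality a.e.\ on $\{v>0\}$.

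Let $Z:=C\cap\{v=0\}$. Almost everywhere on $Z$ we have $D^2v=0$, and hence $\Delta f\ge0$. Since $i_2$ is a null Lagrangian and is nonpositive on traceless symmetric matrices,
\[
\int_{C\setminus Z}i_2(D^2f)=\int_{C\setminus Z}i_2\big(D^2(f-v)\big)\le0 .
\]
By \eqref{garding}, $\int_{C\setminus Z}|D^2f|^2\le c_2\int_C\dist(D^2f,K(S))^2$.

To treat $Z$, let $\Tr X\ge0$ and $Y\in-K_+(S)$. Then $|Y|\le\Tr(X-Y)\le\sqrt3\,|X-Y|$, so $|X|\le3|X-Y|$. Hence $\dist(D^2f,K_+(S))\le3\dist(D^2f,K(S))$ a.e.\ on $Z$. \qed

\subsection{Proof of Proposition \ref{convex}}\label{proofconvex}

For balls $B_r$ with a common centre $x$, write
\[
W(r):=\fint_{B_r}w,\qquad E(r):=\Big(\fint_{B_r}e^2\Big)^{1/2}.
\]
In Steps 1--3 the implicit constants do not depend on $\eta$.

\smallskip\noindent\emph{Step 1: doubling.}
Let $b:=\sqrt3/\kappa$. We claim that for any centre and any $0<r<R$,
\begin{equation}\label{doubling}
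\int_{B_R}w\le\Big(\frac Rr\Big)^b\Big(\int_{B_r}w+\frac1\kappa\int_{B_R}e\Big).
\end{equation}
On the sphere $\partial B_\rho$, \eqref{cone} gives $\Delta f-\partial_\rho^2f\ge2(\kappa w-e)$. The left-hand side equals $\frac2\rho\partial_\rho f$ plus a surface Laplacian. Therefore
\[
\int_{\partial B_\rho}(\kappa w-e)\le\frac1\rho\int_{\partial B_\rho}\partial_\rho f=\frac1\rho\int_{B_\rho}\Delta f\le\frac{\sqrt3}\rho\int_{B_\rho}w .
\]
So the derivative of $\rho^{-b}\int_{B_\rho}w$ is at most $\kappa^{-1}\rho^{-b}\int_{\partial B_\rho}e$, and \eqref{doubling} follows.

From now on we require $2^b\eta\le\kappa/2$. Taking $R=2r$ and absorbing the last term, we get
\begin{equation}\label{doubling2}
E(2r)\le\eta W(2r)\quad\Longrightarrow\quad W(2r)\le2^bW(r).
\end{equation}

\smallskip\noindent\emph{Step 2: a reverse H\"older inequality.}
We claim that
\begin{equation}\label{RH}
\Big(\fint_{B_r}w^2\Big)^{1/2}\lesssim W(2r)+E(2r).
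\end{equation}
By scaling let $r=1$; all norms below are taken over $B_2$. Choose $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $z:=\nabla f-\fint_{B_2}\nabla f$. Then
\[
2\,i_2(D^2f)=\sum_{j,k}\partial_j\partial_k(z_jz_k)-\Delta|z|^2 .
\]
Multiplying \eqref{garding} by $\chi^4$ and integrating by parts gives $\|\chi^2w\|_2\lesssim\|\chi z\|_2+\|e\|_2$. By the Sobolev, H\"older and Poincar\'e--Sobolev inequalities,
\[
\|\chi z\|_2\lesssim\|\chi w\|_{6/5}+\|z\|_{6/5}\lesssim\|w\|_1^{2/3}\,\|\chi^2w\|_2^{1/3}+\|w\|_1 .
\]
Young's inequality now gives \eqref{RH}.

\smallskip\noindent\emph{Step 3: if $E(r)\le\eta W(r)$ for all $r>0$, and $\eta$ is small, then $x\notin N$.}
We may assume $x=0$, $f(0)=0$ and $\nabla f(0)=0$. By \eqref{doubling2}, the values of $W$ at comparable radii are comparable.

Fix $y\ne0$ and let $r=|y|$. For $|v|\le\kappa r/6$, consider the path $z(s):=sy+s(1-s)v$ from $0$ to $y$. The derivative of $f(z)+\nabla f(z)\cdot(y-z)$ along it is $D^2f(z)\,z'\cdot(y-z)$. Hence, by \eqref{cone},
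\begin{align*}
f(y)&=\int_0^1(1-s)\,D^2f(z(s))\big(y+(1-2s)v\big)\cdot(y-sv)\,ds\\
&\ge r^2\int_0^1(1-s)\Big(\frac\kappa2w-e\Big)(z(s))\,ds .
\end{align*}
We average over $v$. If $B^s$ denotes the ball with centre $sy$ and radius $s(1-s)\kappa r/6$, then
\begin{equation}\label{average}
f(y)\ge r^2\int_0^1(1-s)\fint_{B^s}\Big(\frac\kappa2w-e\Big)\,ds .
\end{equation}
Since $B^s\subset B_{2sr}(0)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{errors}
\fint_{B^s}e\lesssim(1-s)^{-3/2}E(2sr)\le\eta\,(1-s)^{-3/2}W(2sr).
\end{equation}

Suppose $s\le1/2$. We have $B_{2sr}(0)\subset B_{3sr}(sy)\subset B_{4sr}(0)$. So \eqref{doubling}, applied with centre $sy$, gives
\[
W(2sr)\lesssim\fint_{B^s}w+E(4sr)\lesssim\fint_{B^s}w+\eta W(2sr).
\]
For small $\eta$ we can absorb the last term. Together with \eqref{errors}, this shows that the inner average in \eqref{average} is at least $cW(2sr)$, with $c>0$. So the range $s\le1/2$ contributes at least $c'r^2W(r)$, with $c'>0$.

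By \eqref{errors}, the range $s\ge1/2$ contributes at least
\[
-c''\eta\,r^2W(r)\int_{1/2}^1(1-s)^{-1/2}\,ds .
\]
Thus $f(y)\ge0$ once $\eta$ is small enough in terms of $S$. We fix such an $\eta$.

\smallskip\noindent\emph{Step 4: covering.}
By periodicity, $E(r)\to\|e\|_{L^2(C)}$ and $W(r)\to\|w\|_{L^1(C)}$ as $r\to\infty$, uniformly in $x$. So there is $r_0$ such that $E(r)<\eta W(r)$ for all $r\ge r_0$ and all centres.

Let $x\in N$. By Step 3 and continuity, there is a largest radius $r<r_0$ with $E(r)\ge\eta W(r)$. For this radius $E(2r)\le\eta W(2r)$, so \eqref{RH} and \eqref{doubling2} give
\[
\Big(\fint_{B_r(x)}w^2\Big)^{1/2}\lesssim W(2r)\lesssim W(r)\lesssim\Big(\fint_{B_r(x)}e^2\Big)^{1/2}.
\]
For an integer $k$, Besicovitch's theorem provides a cover of $N\cap[0,k]^3$ by such balls with bounded overlap. Hence
\[
k^3\int_{N\cap C}w^2\lesssim\int_{[-r_0,k+r_0]^3}e^2 .
\]
We divide by $k^3$ and let $k\to\infty$. \qed

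\subsection{Proof of Theorem \ref{Gclosure}}\label{proofG}

We use the translated energy of \cite{ACLM},
\[
\mathcal E_\sigma(X):=\Tr(X\sigma X^t)-2\theta\,i_2(X).
\]
With $Y:=X-(\Tr X)S$, the relation $\sigma_j=\theta(1-s_j)/s_j$ gives
\[
\frac{\mathcal E_\Sigma(X)}\theta=\sum_i\frac{Y_{ii}^2}{s_i}
+\sum_{i<j}\Big(\frac{1-s_j}{s_j}Y_{ij}^2+2Y_{ij}Y_{ji}+\frac{1-s_i}{s_i}Y_{ji}^2\Big).
\]
This form is positive definite in $Y$, because $s_i+s_j<1$. Therefore
\begin{equation}\label{comparable}
\theta^{-1}\min_{R\in SO(3)}\mathcal E_{R^t\Sigma R}(X)\quad\text{is comparable to}\quad\dist(X,K(S))^2 .
\end{equation}
Since $i_2$ is a null Lagrangian, \eqref{eff} can be written as
\begin{equation}\label{eff2}
\mathcal E_{\sigma^*}(A)=\min_{u\in W^{1,2}_{C,A}}\int_C\mathcal E_{\sigma(x)}(\nabla u)\,dx\ \ge0 .
\end{equation}

\smallskip\noindent\emph{Necessity in (i), and (ii).}
We have $\mathcal E_{\sigma^*}(S^*)=\theta\Tr S^*(1-\Tr S^*)$. So $\Tr S^*\le1$, and the minimizer $u$ in \eqref{eff2} for $A=S^*$ satisfies
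\[
\int_C\dist(\nabla u,K(S))^2\,dx\lesssim1-\Tr S^* .
\]
Suppose that effective conductivities $\sigma_k^*$ converge to $\sigma^*$, and that $\Tr S^*=1$. Proposition \ref{outer}, applied to $S_k^*$, gives $S^*\in\QQ$ in the limit.

For positive definite $S^*$, the distances to $\Kapp$ and to $\QQ$ coincide. So Theorem \ref{stable} gives \eqref{newbound} for effective conductivities, and by continuity on all of $G(\Sigma)$.

\smallskip\noindent\emph{Sufficiency in (i).}
This is the observation of \cite{NM}. Let $A\in\QQ$ have unit trace, and let $u_k$ be approximate solutions with average $A$. Choose $R_k(x)$ measurably so as to attain the minimum in \eqref{comparable} at $X=\nabla u_k(x)$. By \eqref{eff2}, any limit point $\sigma^*$ of the resulting effective conductivities satisfies $\mathcal E_{\sigma^*}\ge0$ and $\mathcal E_{\sigma^*}(A)=0$. So the derivative of $\mathcal E_{\sigma^*}$ vanishes at $A$. This reads $A\sigma^*=\theta(I-A)$, that is, $S^*=A$.

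\smallskip\noindent\emph{Proof of (iii).}
Fix $p\in\{p_-,p_+\}$ and $\tau\in(0,1)$, and take $X_\tau$ and $n$ from Lemma \ref{sides}. For $i=0,1$ put $\sigma^{(i)}:=\theta\big((\Tr X_i)X_i^{-1}-I\big)$. Then $\sigma^{(0)}=\Sigma$, and $\sigma^{(1)}\in G(\Sigma)$ by (i). Rotate $\Sigma$ by an angle $t$ about $\e_2$ and layer it with $\sigma^{(1)}$, with normal $n$ and with volume fraction $\tau$ of $\sigma^{(1)}$. The result $\sigma^*(t)\in G(\Sigma)$ depends smoothly on $t$.

At $t=0$, the fields $X_i$ and the currents $\theta((\Tr X_i)I-X_i)$ satisfy the jump conditions. So $S^*(0)=X_\tau/\Tr X_\tau$. The function $1-\Tr S^*(t)$ is nonnegative and vanishes at $0$, hence it is $O(t^2)$.

The eigenvalue of $\sigma^*(t)$ on $\e_2$ does not depend on $t$, and it is the middle one for small $t$. By the layering formula, the determinant of $\sigma^*(t)$ on $\e_2^\perp$ is the mean of the corresponding determinants $D_0,D_1$ of the two layers. The weights are proportional to the volume fractions divided by $\sigma n\cdot n$. These weights have nonzero derivative at $t=0$, since $n_1n_3\ne0$ and $\sigma_1\neq\sigma_3$. If $b_1,b_3$ are the eigenvalues of $X_i$ on $\e_2^\perp$, then
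\[
D_i=\theta^2\Big(1+\frac1{b_1}\Big)\Big(1+\frac1{b_3}\Big).
\]
As $X_1-X_0$ is semidefinite and nonzero, $D_0\ne D_1$.

It follows that at $t=0$ the two extreme eigenvalues of $S^*(t)$ move with nonzero and opposite velocities. So $m$ is stationary there, while $d$ is not. Hence $q_p(S^*(t))\le-c|t|$ for small $t$ of one sign, with $c>0$. For these $t$, the distance from $S^*(t)$ to $\QQ$ is at least a fixed multiple of $|t|$, whereas $1-\Tr S^*(t)=O(t^2)$. \qed

\appendix
\section{Laminates and piecewise affine maps}\label{CT}

A \emph{laminate of finite order} is a probability measure obtained from a Dirac mass in finitely many steps. Each step replaces an atom $\alpha\,\delta_X$ by $\alpha\big(t\,\delta_Y+(1-t)\,\delta_Z\big)$, where $X=tY+(1-t)Z$, $t\in[0,1]$ and $Y-Z$ has rank one. These steps preserve the barycenter and the mean of the determinant. A continuous map is \emph{piecewise affine} on $\Omega$ if it is affine on each of countably many disjoint open sets that cover $\Omega$ up to a null set.

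We use the following result, stated in \cite[Proposition A.2]{ANP}; see also \cite[Proposition 2.3]{AFS} and \cite[Chapter 3]{Kir}.

\begin{proposition}\label{maps}
Let $\nu=\sum_i\alpha_i\delta_{A_i}$ be a laminate of finite order with barycenter $A$, where the $A_i$ are distinct symmetric matrices. Let $\Omega\subset\R^3$ be bounded and open, and let $\delta>0$ be small. There is a piecewise affine Lipschitz map $u:\overline\Omega\to\R^3$, with symmetric gradient, such that $u=Ax$ on $\partial\Omega$, $|u-Ax|<\delta$ in $\Omega$, and
\[
\big|\{x\in\Omega:\ |\nabla u(x)-A_i|<\delta\}\big|=\alpha_i|\Omega|\qquad\text{for every }i .
\]
\end{proposition}

\end{document}
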